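# The optimal regularity of calibrations in every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Y. Zhang asked whether a smooth closed submanifold $M^m\subset X^n$ that minimizes mass in its real homology class must have a smooth calibration, and he gave counterexamples for $m\ge7$. We settle the question for all $(m,n)$. A smooth calibration always exists if and only if $n=m+1\le7$. A continuous one always exists if and only if $n=m+1\le7$ or $m=1$. We also construct a mass-minimizing cone of the least possible dimension, three, that has a calibration singular only at the origin but no continuous calibration.

## 1. Introduction

Let $(X^n,g)$ be a closed smooth Riemannian manifold. Let $M^m\subset X$ be a closed oriented embedded submanifold, with $1\le m<n$. Call $M$ *minimizing* if it has least mass among the real normal cycles in its homology class.

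A *calibration of $M$* on an open set $U\supset M$ is a weakly closed $L^\infty$ $m$-form $\phi$ on $U$, of comass at most $1$ almost everywhere, such that $\langle[\phi],[M]\rangle=\operatorname{vol}M$. For continuous $\phi$ this is the usual notion [HL]. Unless stated otherwise, $U=X$.

Federer [F, §4] proved that $M$ is minimizing if and only if it has a calibration. The *duality question* of [Z2] asks whether the calibration can be chosen smooth.

### Previous results

- Zhang [Z1, Example 3] constructed minimizing hypersurfaces of dimension $m\ge7$ with no continuous calibration. Products give examples in higher codimension.
- Liu [L, Theorem 1.3], answering a question of Freedman, constructed such hypersurfaces for which every calibration is discontinuous on a set of positive $\mathcal H^{m-7}$-measure. The regularity problem in codimension one is also discussed in [FH, Appendix A] and [Ba].
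- In [Z2], Zhang proved that Lawlor cones have calibrations singular only at the origin. He also proved that cones over minimal products with a hypersurface factor have no continuous calibration. This gave new counterexamples in higher codimension. In [Z3] he removed the hypersurface assumption.
- For $m=1$, a theorem of Bernard [Be] gives Lipschitz calibrations (see §5).

All these counterexamples are detected by a second, singular minimizer in the class of $M$, and they all have $m\ge7$. This bound is inherent in the cones used. Singular minimizing hypercones have dimension at least $7$. A $k$-dimensional minimal product has a parallel unit normal whose shape operator has squared norm $k$, so stability of its cone forces $(k-1)^2\ge4k$, that is, $k+1\ge7$.

The low-dimensional non-calibrated examples in [L, Z2] are of another kind: they minimize over $\mathbb Z$ but not over $\mathbb R$.

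### New results

**Main Theorem.** *The best regularity that can be guaranteed for a calibration of a minimizing $M^m\subset X^n$ is the following.*

| Dimensions | There is always a calibration that is | There may be none that is |
|---|---|---|
| $n=m+1\le7$ | $C^\infty$ | |
| $m=1,\ n\ge3$ | Lipschitz | $C^1$ |
| all other $(m,n)$ | $L^\infty$ | continuous |

This follows from Theorems A–C below, Federer's theorem, and Zhang's examples for $n=m+1\ge8$.

**Theorem A.** *Let $X$ be oriented and let $M$ be a minimizing hypersurface. The following are equivalent.*

1. *$M$ has a smooth calibration.*
2. *$M$ has a continuous calibration.*
3. *Every integral cycle homologous to $M$ and of the same mass is supported on a smooth embedded hypersurface.*

*These conditions hold if $n\le7$, and in any dimension if $M$ is the only minimizer in its class.*

So in codimension one Zhang's obstruction is the only obstruction. The conclusion for $n\le7$ extends to non-orientable $X$. Indeed, the lift of $M$ to the orientation cover is minimizing, since competitors can be pushed forward, and a calibration of the lift can be averaged under the deck transformation.

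**Theorem B.** *Let $m\ge2$ and $n-m\ge2$. There are smooth metrics on $T^n=\mathbb R^n/\mathbb Z^n$, arbitrarily $C^\infty$-close to the flat metric, such that:*

1. *$M=T^m\times\{0\}$ is the unique mass minimizer in its real homology class;*
2. *every calibration of $M$, on any neighbourhood of $M$, is discontinuous at every point of $M$.*

Thus the obstruction already occurs for surfaces in four-manifolds. It needs no second minimizer, and the forced discontinuity set contains all of $M$.

**Theorem C.** *Every minimizing curve has a Lipschitz calibration. For every $n\ge3$ there is a smooth metric on $T^n$ with a minimizing closed curve that has no $C^1$ calibration on any neighbourhood.*

The first statement is a direct consequence of [F] and [Be]. The second adapts the pendulum example of weak KAM theory discussed in [Be].

Our last result lowers the dimension of the cone examples in [Z2, Z3] from at least seven to three. Let $P_t=\{(x,tx):x\in\mathbb R^3\}\subset\mathbb R^6$, oriented by $x$.

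**Theorem D.** *For small $\tau>0$, the cone $P_{-\tau}+P_0+P_\tau$ is calibrated by a closed form of comass at most $1$ that is smooth on $\mathbb R^6\setminus\{0\}$. It is therefore mass-minimizing. It has no continuous calibration on any neighbourhood of $0$.*

Dimension three is optimal. By Morgan [Mo], a two-dimensional area-minimizing cone is a sum of planes that are complex for one orthogonal complex structure on their span. Such a cone is calibrated by a constant form.

## 2. Regularization

We use de Rham's regularization [dR, §15]. It is a finite composition of averages of pull-backs by diffeomorphisms that are supported in coordinate balls and $C^1$-close to the identity. Write $\|\cdot\|$ for the pointwise comass.

**(R)** For a bounded closed form $\phi$ on $X$ and $\epsilon>0$, there is a cohomologous smooth closed form $\phi_\epsilon$ with
$$\|\phi_\epsilon\|(p)\le(1+\epsilon)\operatorname*{ess\,sup}_{B_\epsilon(p)}\|\phi\|\qquad(p\in X).$$
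If $\phi$ is smooth outside a compact set $C$, one can arrange that $\phi_\epsilon=\phi$ outside any given neighbourhood of $C$.

In particular, if $\|\phi\|\le\lambda$ almost everywhere and $\lambda$ is continuous, then every normal cycle $T$ satisfies
$$\langle[\phi],[T]\rangle\le\int\lambda\,d\|T\|.\tag{1}$$

## 3. Hypersurfaces: proof of Theorem A

We may assume $X$ is connected. Identify $(n-1)$-forms with vector fields, so that closed means divergence-free and comass means length.

Let $\mathcal M_N$ be the set of integral cycles homologous to $NM$ with mass $N\operatorname{vol}M$, which is the least possible mass. Put
$$K=\bigcup_{T\in\mathcal M_1}\operatorname{spt}T.$$
We use two standard facts about area-minimizing integral currents of codimension one [S, Chapter 7].

- The support is a smooth embedded hypersurface near any point with a tangent cone supported in a hyperplane. If $n\le7$, it is smooth everywhere.
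- $\mathcal M_1$ is compact under weak convergence, and along a convergent sequence the supports converge in Hausdorff distance. In particular $K$ is compact.

The first fact gives (3) when $n\le7$. The implication (1)⇒(2) is trivial.

The implication (2)⇒(3) is Zhang's argument. A continuous calibration $Y$ calibrates every $T\in\mathcal M_1$. A tangent cone of $T$ at $p$ then has constant normal $Y(p)$, so it is a multiple of a hyperplane.

Now assume (3). We construct a smooth calibration near $K$ and then extend it across the components of $X\setminus K$.

### Step 1. Every $T\in\mathcal M_N$ is supported in $K$

We use the level-set decomposition (compare [F, §5]). Write $[u]$ for the $n$-current defined by a function $u$. Since $H_{n-1}(X;\mathbb Z)$ is torsion-free, $T=NM+\partial[u]$ for an integer-valued $u\in BV(X)$. Set
$$T_k=M+\partial\big[\lfloor(u+k)/N\rfloor\big],\qquad0\le k<N.$$
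Locally $M=\partial[c]$ with $c$ integer-valued. With $F=Nc+u$, we have locally
$$T=\partial[F],\qquad T_k=\sum_{l\equiv-k\ (\mathrm{mod}\ N)}\partial[1_{\{F\ge l\}}].$$
The coarea formula gives $\sum T_k=T$ and $\sum\mathbf M(T_k)=\mathbf M(T)$. Each $T_k$ is homologous to $M$, so each lies in $\mathcal M_1$. This proves the claim.

By (3) and the constancy theorem, the nested sets $\{F\ge l\}$ have smooth minimal boundaries. The strong maximum principle then shows that $\operatorname{spt}T$ is a smooth embedded hypersurface.

Call a component of the support of some $T\in\mathcal M_1$, oriented by $T$, a *leaf*. If $T,T'\in\mathcal M_1$, then $T+T'\in\mathcal M_2$ and there is no cancellation in the sum. Hence two leaves that meet coincide, with the same orientation.

If $\Sigma$ is a leaf of $T$ and $\Sigma'$ is a hypersurface homologous to $\Sigma$, comparison with $T-\Sigma+\Sigma'$ gives
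$$\operatorname{vol}\Sigma'\ge\operatorname{vol}\Sigma,\quad\text{and equality implies }\Sigma'\subset K.\tag{2}$$

### Step 2. A calibration near one leaf

**Lemma 1.** *A neighbourhood of a leaf $\Sigma$ is smoothly foliated by graphs $\Sigma_t$ over $\Sigma=\Sigma_0$, with unit normal $\nu$, and carries a smooth divergence-free field $Y$ with the following property. If $\operatorname{vol}\Sigma_t=\operatorname{vol}\Sigma$, then $Y=\nu$ on $\Sigma_t$. Otherwise $|Y|<1$ on $\Sigma_t$.*

*Proof.* We start with the standard constant mean curvature foliation. Let $H(v)$ be the mean curvature of the normal graph of $v$, with the convention $H=\operatorname{div}\nu$. Its linearization is the Jacobi operator $L$, and $L\ge0$ by (2).

Consider the map
$$C^{2,\alpha}\times\mathbb R\to C^{0,\alpha}\times\mathbb R,\qquad(v,c)\mapsto\Big(H(v)-c,\int_\Sigma v\Big).$$
Its linearization at $0$ has index zero and is injective. Indeed, $Lv=c$ and $\int v=0$ give $\int vLv=0$. Then $v$ is zero or a first eigenfunction, and the latter is excluded by $\int v=0$.

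So there is a smooth family $v_t$ with $H(v_t)=c(t)$ and $\int v_t=t$. At $t=0$ we have $L\dot v=c'(0)$ and $\int\dot v=1$. There are two cases.

- If $L>0$, then $c'(0)=\int\dot vL\dot v>0$, and $\dot v>0$ by the maximum principle.
- If $\ker L\ne0$, pairing with a positive element of the kernel gives $c'(0)=0$. Thus $\dot v\in\ker L$, and again $\dot v>0$.

In both cases the graphs $\Sigma_t$ of $v_t$ foliate a neighbourhood of $\Sigma$. Following normal trajectories, write $g=\ell^2dt^2+g_t$. Put $a(t)=\operatorname{vol}\Sigma_t$, so that $a'(t)=c(t)\int_{\Sigma_t}\ell$.

If $L>0$, take $Y=\exp\big(-\int_0^tc\,\ell\,dt\big)\nu$. It is divergence-free, and $|Y|<1$ for small $t\ne0$.

If $\ker L\ne0$, let $\psi_t$ be the mean-zero solution of
$$\Delta_{\Sigma_t}\psi_t=\frac1{a(t)}-\frac{\ell}{\int_{\Sigma_t}\ell},$$
and put
$$Y=\frac{a(0)}{a(t)}\Big(\nu+\frac{a'(t)}{\ell}\nabla^{\Sigma_t}\psi_t\Big).$$
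For fields $Z$ tangent to the $\Sigma_t$ one has $\operatorname{div}Z=\ell^{-1}\operatorname{div}_{\Sigma_t}(\ell Z)$. Hence
$$\operatorname{div}Y=\frac{a(0)}a\Big(c-\frac{a'}{a\ell}+\frac{a'}\ell\Delta_{\Sigma_t}\psi_t\Big)=0.$$

Let $e=a-a(0)$. Then $e\ge0$, $e(0)=e'(0)=e''(0)=0$, and for some constant $C>0$,
$$|Y|^2\le\frac{1+Ce'^2}{1+2e/a(0)}.$$
We conclude with Glaeser's inequality. Fix $0<\mu<1/(Ca(0))$, and choose $\sigma$ with $|e''|\le\mu$ on $[-2\sigma,2\sigma]$. For $|t|\le\sigma$ we have $|e'(t)|\le\mu\sigma$, so Taylor's theorem gives
$$0\le e\big(t-e'(t)/\mu\big)\le e(t)-\frac{e'(t)^2}{2\mu}.$$
Thus $e'^2\le2\mu e$. It follows that $|Y|<1$ where $e>0$, and $Y=\nu$ where $e=0$. ∎

### Step 3. A calibration near $K$

We claim that, in a small enough neighbourhood of $\Sigma$, the unit normal of every $T\in\mathcal M_1$ equals $Y$.

Suppose this fails for $T_i$ at points $p_i\to p\in\Sigma$. Pass to a limit $T_\infty\in\mathcal M_1$. Its support contains $p$, so $\Sigma$ is a leaf of $T_\infty$, with some multiplicity $q\ge1$. Choose a thin tube $V$ around $\Sigma$ whose closure meets $\operatorname{spt}T_\infty$ only in $\Sigma$.

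For large $i$, the restriction of $T_i$ to $V$ is a cycle homologous in $V$ to $q\Sigma$. By minimality its mass is at most $q\operatorname{vol}\Sigma$, which is the flux of $Y$ through it. So it is calibrated by $Y$, a contradiction.

Together with (2), the claim shows that $K=\{|Y|=1\}$ near $\Sigma$.

Inside this neighbourhood choose a closed slab $S=\bigcup_{s\le t\le s'}\Sigma_t$, with $s<0<s'$, such that each of $\Sigma_s,\Sigma_{s'}$ either misses $K$ or lies in the interior of $K$. This is possible because, on each side of $\Sigma$, either some $\Sigma_t$ misses $K$ or all of them lie in $K$.

Cover $K$ by the interiors of finitely many such slabs $S_j$, with fields $Y_j$, $j\ge1$. Define $Y(p)=Y_j(p)$, where $j$ is the least index with $p\in S_j$. On $K$ the $Y_j$ agree. A point of $\partial K$ lies on no $\partial S_j$, so the index is constant near it. Therefore $Y$ is smooth and divergence-free near $K$.

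Multiplying by a cutoff, we obtain a smooth field $Y_0$ on $X$ such that:

- $Y_0$ is the unit normal of every leaf;
- $|Y_0|<1$ on $X\setminus K$;
- $f=\operatorname{div}Y_0$ has compact support in $X\setminus K$.

### Step 4. A strict inequality in each gap

Let $G$ be a component of $X\setminus K$. A component of $S_j\setminus K$ that misses $\partial S_j$ is a whole component of $X\setminus K$. So $G\cap S_j$ consists of at most two sub-slabs.

Hence $\partial G$ is a finite union of leaves, near each of which $G$ is a one-sided or two-sided collar. For large $k$, the sets
$$G_k=\{p\in G:\operatorname{dist}(p,\partial G)>1/k\}$$
have smooth boundaries of uniformly bounded area.

For $v\in BV_{\rm loc}(G)$ define
$$\mathcal J(v)=\int_G\big(|Dv|-Y_0\cdot Dv\big)-\int_Gfv\ \in(-\infty,+\infty].$$
The first integrand is a nonnegative measure.

**Lemma 2.** *We have $\int_Gf=0$ and $\mathcal J\ge0$. Moreover $\mathcal J(v)=0$ only for constant $v$.*

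*Proof.* First let $v=\pm1_E$, with $E\subset G$ and $\mathcal J(v)<\infty$. By the Gauss–Green formula, $\int_{G_k}Y_0\cdot Dv$ is bounded uniformly in $k$. Hence $|Dv|(G)<\infty$, and $v$, extended by zero, belongs to $BV(X)$.

Let $R$ be the null-homologous integral cycle whose vector normal measure is $Dv$. Let $T\in\mathcal M_N$ be a sum of elements of $\mathcal M_1$ whose supports cover $\partial G$. On $\partial G$, oriented by $Y_0$, the multiplicity of $T$ is at least $1$ and that of $R$ is $0$ or $\pm1$. In $G$ we have $T=0$. Since $\int_XY_0\cdot Dv=-\int_Gfv$,
$$\mathbf M(T+R)-\mathbf M(T)=|Dv|(G)+\int_{\partial G}Y_0\cdot Dv=\mathcal J(v).$$
So $\mathcal J(v)\ge0$. If equality holds, then $T+R\in\mathcal M_N$ is supported in $K$ by Step 1, and so $Dv=0$ in $G$.

Taking $v=\pm1_G$ gives $\int_Gf=0$. The coarea formula now yields $\mathcal J(v)=\int_{\mathbb R}\mathcal J(1_{\{v>s\}})\,ds$ for every $v$, and the lemma follows. ∎

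### Step 5. Filling the gaps

There is a $k$ such that
$$\Big(1+\frac1k\Big)\int_Gfv\le\int_{G_k}\big(|\nabla v|-Y_0\cdot\nabla v\big)\qquad\text{for all }v\in C^\infty(G).\tag{3}$$
Otherwise, for each $k$ take a counterexample $v_k$, scaled so that $\int fv_k=1$. Since $|Y_0|<1$ on the connected set $G$, the $v_k$ are bounded in $BV_{\rm loc}(G)$ after subtracting constants. A subsequence converges in $L^1_{\rm loc}$ to some $v$ with $\int fv=1$. By lower semicontinuity, $\mathcal J(v)\le0$. Lemma 2 makes $v$ constant, so $\int fv=0$, a contradiction.

Apply the Hahn–Banach theorem to the linear functional $\nabla v\mapsto(1+1/k)\int fv$ and the sublinear functional $\xi\mapsto\int_{G_k}(|\xi|-Y_0\cdot\xi)$. By (3), we obtain a field $Z\in L^\infty$, vanishing outside $G_k$, with
$$|Y_0+Z|\le1,\qquad\operatorname{div}Z=-(1+1/k)f\quad\text{in }G.$$
Put $Z_G=\frac k{k+1}Z$. Then in $G$,
$$\operatorname{div}(Y_0+Z_G)=0,\qquad|Y_0+Z_G|\le\frac{k+|Y_0|}{k+1}<1.$$

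Do this for the finitely many $G$ that meet $\operatorname{spt}f$. The field $Y_0+\sum Z_G$ is divergence-free on $X$. It equals $Y_0$ outside a compact set $C\subset X\setminus K$, and near $C$ its length is bounded by a constant less than $1$. Regularizing near $C$ by (R) gives a smooth calibration of $M$. ∎

## 4. Dimension and codimension at least two: proof of Theorem B

Two transverse calibrated planes in $\mathbb R^4$ determine a calibrating $2$-form. We arrange such pairs, with both intersection signs, to accumulate at every point of $M$. The metrics are built from vector fields, in the spirit of Mañé's Lagrangians.

**Lemma 3.** *Let $a>1$ and $b=\sqrt{a-1/a}$. Let $U_1,U_2\in\mathbb R^2$ be orthogonal vectors of length at most $1$. On $\mathbb R^2_x\times\mathbb R^2_y$ put*
$$g=a|dx|^2+|dy|^2-2b\sum_{i=1}^2dx_i\,(U_i\cdot dy),\qquad\omega=dx_1\wedge dx_2-\frac{\det(U_1,U_2)}a\,dy_1\wedge dy_2,\tag{4}$$
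$$\xi_1=(\partial_{x_1}+bU_1)\wedge\partial_{x_2},\qquad\xi_2=\partial_{x_1}\wedge(\partial_{x_2}+bU_2).$$
*Then:*

1. *$g$ is positive definite and $\omega$ has comass at most $1$.*
2. *If $|U_i|=1$, then $|\xi_i|_g=\omega(\xi_i)=1$.*
3. *If $|U_1|=|U_2|=1$, then $\omega$ is the only $2$-form of comass at most $1$ that equals $1$ on both $\xi_1$ and $\xi_2$.*

*Proof.* Rotate the $y$-plane so that $U_i=s_i\partial_{y_i}$, with $s_i\in[-1,1]$. The coordinate planes $E_i$ of $(x_i,y_i)$ are $g$-orthogonal, and $\omega$ vanishes on each. The metric on $E_i$ has matrix $G_{s_i}$, and $\omega$ pairs $E_1$ with $E_2$ by the matrix $F$, where
$$G_s=\begin{pmatrix}a&-bs\\-bs&1\end{pmatrix},\qquad F=\begin{pmatrix}1&0\\0&-s_1s_2/a\end{pmatrix}.$$
Since $\det G_s\ge1/a$, the metric is positive definite.

For the comass bound it suffices, by Cauchy–Schwarz, that $|v_1^TFv_2|\le|v_1|_g|v_2|_g$ for $v_i\in E_i$. This is equivalent to
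$$\begin{pmatrix}G_{s_1}&F\\F&G_{s_2}\end{pmatrix}\ge0.$$
This matrix is affine in each $s_i$ separately, so we may assume $s_i=\pm1$. Changing the signs of the $y_i$, we may assume $s_1=s_2=1$. The condition then becomes
$$G_1\pm F=\begin{pmatrix}a\pm1&-b\\-b&1\mp1/a\end{pmatrix}\ge0.$$
Both matrices have positive diagonal and determinant zero. This proves (1).

If $|U_1|=1$, the two factors of $\xi_1$ are $g$-orthogonal with squared lengths $1/a$ and $a$, and $\omega(\xi_1)=1$. The same argument applies to $\xi_2$. This proves (2).

For (3), write such a form as $g(J\cdot,\cdot)$ with $\|J\|\le1$. If it calibrates the plane with oriented orthonormal basis $e,e'$, then $Je=e'$ and $Je'=-e$. The planes $\xi_1,\xi_2$ span $\mathbb R^4$, so $J$ is determined. ∎

### One block

Choose two smooth embedded closed curves in the open unit disc that meet in exactly two points, near which they are straight and orthogonal. Let $d_1,d_2$ be their signed distance functions. Put
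$$U_i=\beta(d_i)\nabla^\perp d_i,\qquad R_i=\{|d_i|<\sigma\},$$
where $\beta\in C_c^\infty(-2\sigma,2\sigma)$, $0\le\beta\le1$, and $\beta=1$ on $[-\sigma,\sigma]$. For small $\sigma$:

- $U_1,U_2$ are smooth, compactly supported in the disc, and everywhere orthogonal;
- $|U_i|=1$ on $R_i$, and the flow of $U_i$ preserves $R_i$ and Lebesgue measure;
- $R_1\cap R_2$ consists of two squares $Q^\pm$, on which $\det(U_1,U_2)=\pm1$.

Both signs occur because two closed plane curves have intersection number zero.

### The metric

For $j\ge3$, let $D_j$ be the disc with centre $(2^{-j},0)$ and radius $2^{-j-2}$. Copy the block into each $D_j$ by a translation and dilation, keeping the lengths of the vectors. Write $R_{ij}$ and $Q_j^\pm$ for the copies of the sets. Put $U_i=0$ outside the discs.

Choose $\chi_j\in C_c^\infty(D_j)$, nonnegative and equal to $1$ on the supports of $U_1,U_2$ in $D_j$. For $\epsilon_j>0$, put
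$$a=1+\sum_j\epsilon_j\chi_j,\qquad a_j=1+\epsilon_j,\qquad b=\sqrt{a_j-1/a_j}\ \text{ on }D_j.$$
Define $g$ and $\omega$ on $T^2_x\times T^2_y$ by (4). If the $\epsilon_j$ are small and decrease fast enough, $g$ is smooth and as $C^\infty$-close to flat as we wish.

The form $\omega$ is bounded and weakly closed, since its second term is a top-degree form on $T^2_y$. Its comass is at most $1$. On the supports of the $U_i$ this is Lemma 3, and elsewhere the comass is $1/a$.

Use coordinates $(x,x',y,y')\in T^2\times T^{m-2}\times T^2\times T^{n-m-2}$, so that $M=\{y=0,\ y'=0\}$. Let $\mu$ be the volume form of $T^{m-2}$ and let $\zeta$ be its unit $(m-2)$-vector. Put
$$g_0=g+|dx'|^2+|dy'|^2,\qquad\Omega=\omega\wedge\mu.$$
Then $\Omega$ is closed and $\langle[\Omega],[M]\rangle=1=\operatorname{vol}M$. Its $g_0$-comass is at most $1$, because contracting a unit simple $m$-vector with $\mu$ gives a simple $2$-vector of norm at most $1$.

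Let $B_j=\{|y'|<2^{-j}\}$; if $n-m=2$, this is a point, of measure $1$. By Lemma 3(3) and compactness, there is $\delta_j>0$ such that, for any $2$-form $\omega'$ on $\mathbb R^4$ at a point over $Q_j^\pm$,
$$\|\omega'\|_g\le1+\delta_j\ \text{ and }\ \omega'(\xi_1),\omega'(\xi_2)\ge1-\delta_j\quad\Longrightarrow\quad\Big|\omega'(\partial_{y_1},\partial_{y_2})\pm\frac1{a_j}\Big|<\frac1j.\tag{5}$$
Choose $0<\eta_j\le\delta_j$ with
$$2\eta_j/\delta_j\le|Q_j^\pm\times B_j|/j,\tag{6}$$
where $|\cdot|$ denotes Lebesgue measure.

Take a smooth, $C^\infty$-small function $\eta(y,y')\ge0$ that vanishes only at the origin and satisfies $\eta\le\eta_j$ on $D_j\times B_j$. Such a function is obtained by summing a compactly supported partition of unity on $T^{n-m}\setminus\{0\}$ with sufficiently small positive coefficients. Our metric is
$$\hat g=(1+\eta)^{2/m}g_0.$$

### Uniqueness of the minimizer

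We have $\|\Omega\|_{\hat g}\le(1+\eta)^{-1}$. By (1), every normal cycle $T$ homologous to $M$ satisfies
$$1\le\int(1+\eta)^{-1}d\|T\|\le\mathbf M(T).$$
If $\mathbf M(T)=1$, then $T$ is supported in $M$, and $T=M$ by the constancy theorem.

### Discontinuity

Let $\phi$ be a $\hat g$-calibration of $M$ on a neighbourhood, which we may take to be $T^m\times B$ for a ball $B$. For large $j$ it contains the closures of the sets $A_{ij}=T^m\times R_{ij}\times B_j$. Define currents by
$$T_{ij}(\psi)=\int_{A_{ij}}\psi(\xi_i\wedge\zeta),$$
integrating against Lebesgue measure.

The vector fields that form $\xi_i\wedge\zeta$ commute and preserve Lebesgue measure on $A_{ij}$. By Cartan's formula for $d\psi$, the current $T_{ij}$ is therefore a cycle. Testing with $dx_1\wedge dx_2\wedge\mu$ shows that it is homologous to $|A_{ij}|M$ in $T^m\times B$.

Put $\omega'(v,w)=\phi(v\wedge w\wedge\zeta)$ for $v,w\in\mathbb R^2_x\times\mathbb R^2_y$. Apply $T_{ij}$ to mollifications of $\phi$ and pass to the limit. This gives
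$$\int_{A_{ij}}\omega'(\xi_i)=|A_{ij}|.$$

Almost everywhere on $A_{ij}$ we have $\|\omega'\|_g\le1+\eta_j$ and $|\xi_i|_g=1$. So $1+\eta_j-\omega'(\xi_i)$ is nonnegative there and has integral at most $\eta_j$. It exceeds $\delta_j$ on a set of measure at most $\eta_j/\delta_j$.

By (6), the hypotheses of (5) thus hold on $T^m\times Q_j^\pm\times B_j$ outside a subset of relative measure at most $1/j$. Consequently, for every nonempty open $V\subset T^m$ and all large $j$, the coefficient
$$\phi(\partial_{y_1}\wedge\partial_{y_2}\wedge\zeta)$$
is within $1/j$ of $\mp1/a_j$ on a subset of $V\times Q_j^\pm\times B_j$ of positive measure.

The sets $Q_j^\pm\times B_j$ shrink to the origin, and $a_j\to1$. So this coefficient has essential oscillation at least $2$ in every neighbourhood of every point of $M$. ∎

## 5. Curves: proof of Theorem C

Bernard's theorem [Be] states the following. Let $H$ be a smooth Hamiltonian on the cotangent bundle of a closed manifold, fibrewise superlinear and with positive definite fibre Hessian. If some Lipschitz function satisfies $H(x,du)\le c$ almost everywhere, then some $C^{1,1}$ function does.

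Write Federer's calibration as $\gamma+du$, with $\gamma$ smooth and closed and $u$ Lipschitz. Apply the theorem with $H(x,p)=|p+\gamma_x|^2$ and $c=1$. The result is a Lipschitz calibration.

For the counterexample it suffices to treat $n=3$. For larger $n$, multiply by a flat torus and restrict calibrations to a slice.

Write $T^3=T^1_t\times T^2$ and use polar coordinates $(r,\theta)$ near $0\in T^2$. Let $b(r)=\sum_{j\ge3}\epsilon_j\chi_j(r)$, where $\chi_j$ is a bump function supported in $|r-2^{-j}|<2^{-j-2}$ and equal to $1$ near $2^{-j}$. Set
$$\alpha=\frac2\pi\,b\,d\theta,\qquad W=b'^2+\frac{b^2\sin^2\theta}{r^2}.$$
For small, rapidly decreasing $\epsilon_j>0$, these are smooth on $T^2$ and $W<1$. Define a metric by its norm on covectors:
$$|c\,dt+p|_g^2=(1-W)c^2+|p+c\alpha|^2.$$
The curve $M=T^1\times\{0\}$ has length $1$.

Let $h$ be the periodic function with $h(0)=0$ and $h'=|\sin\theta|-2/\pi$. Then $|h|\le1$, and the Lipschitz function $u=b(r)h(\theta)$ satisfies
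$$du+\alpha=hb'\,dr+b|\sin\theta|\,d\theta,\qquad|du+\alpha|^2\le W.$$
So $dt+du$ is a calibration of $M$, and $M$ is minimizing.

Suppose $M$ has a $C^1$ calibration on $T^1\times B$, for a disc $B$. Averaging in $t$ gives one of the form $dt+p$, with $p$ a closed $C^1$ form on $B$ and $|p+\alpha|^2\le W$. On a circle $r=2^{-j}$ inside $B$, this gives
$$(p+\alpha)(\partial_\theta)\le\epsilon_j|\sin\theta|.$$
Both sides have integral $4\epsilon_j$, so they are equal. The left side is $C^1$ and the right side is not, a contradiction. ∎

## 6. Three planes: proof of Theorem D

### There is no continuous calibration

The value at $0$ of a continuous calibration would be a constant form of comass at most $1$ calibrating all three planes. Its value on $\bigwedge_{i=1}^3(e_i,te_i)$ is a polynomial $p(t)$ of degree at most $3$.

The function $(1+t^2)^{3/2}-p(t)$ is then nonnegative with three double zeros. By Rolle's theorem its fourth derivative has a zero. But that derivative is $9(1+t^2)^{-5/2}>0$, a contradiction.

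### Notation for the construction

We construct a single form that calibrates every $P_t$ with $|t|\le\tau$. As in Lawlor's method [La], all $3$-forms below have coefficients homogeneous of degree $0$. We regard them as functions on the compact space $S^5\times\mathrm{Gr}$, where $\mathrm{Gr}$ is the Grassmannian of oriented $3$-planes in $\mathbb R^6$.

For $z=(x,y)$ and a $3\times3$ matrix $A$, write $\phi[z,A]$ for the value of $\phi_z$ on $\bigwedge_i(e_i,Ae_i)$. This $3$-vector has norm $J(A)$, where
$$J(A)^2=1+|A|^2+|\operatorname{cof}A|^2+(\det A)^2.$$
For $x\ne0$ set
$$r=|x|,\quad e=\frac xr,\quad t=\frac{x\cdot y}{r^2},\quad w=y-tx,\quad u=\frac wr,\quad B=A-tI.$$
Then $w\perp x$. Along a graph through $z$ with derivative $A$,
$$\nabla t=\frac{u+B^Te}r,\qquad Dw=B-x\otimes\nabla t.\tag{7}$$
For an $\mathbb R^3$-valued function $Z(x,y)$, put $\mathcal DZ=d(\iota_Z\,dx_1\wedge dx_2\wedge dx_3)$. Then $\mathcal DZ[z,A]$ is the $x$-divergence of $Z$ restricted to that graph.

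### Step 1. A degenerate constant calibration

Omitting wedge signs, let
$$\phi_0=dx_1dx_2dx_3+\tfrac12\big(dx_1dy_2dy_3+dy_1dx_2dy_3+dy_1dy_2dx_3\big).$$
Then $\phi_0[z,A]=1+\frac12\sigma_2(A)$, where
$$\sigma_2(A)=\operatorname{tr}\operatorname{cof}A=\tfrac12\big((\operatorname{tr}A)^2-\operatorname{tr}A^2\big).$$
Let $A^\circ$ be the trace-free part of $A$, with symmetric part $S$ and skew part $R$. Then
$$q(A):=\tfrac12\big(|A|^2-\sigma_2(A)\big)=\tfrac34|S|^2+\tfrac14|R|^2\ge\tfrac14|A^\circ|^2.$$
Since $\sigma_2^2\le3|\operatorname{cof}A|^2$,
$$J^2-\big(1+\tfrac12\sigma_2\big)^2\ge2q(A)+\tfrac14|\operatorname{cof}A|^2.$$
The right side vanishes only at $A=0$. On planes that are not graphs over the $x$-space, $|\phi_0|\le\sqrt3/2$. So $\phi_0$ has comass $1$ and calibrates only $P_0$.

The defect $E(A)=J(A)-1-\frac12\sigma_2(A)$ satisfies, for some $c_0>0$,
$$E(A)=q(A)+O(|A|^4),\qquad E(A)\ge c_0|A^\circ|^2\quad\text{for }|A|\le1.\tag{8}$$

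### Step 2. A strict calibration of $P_0$

Let $s=r/|z|$. Choose a smooth nondecreasing $\chi(s)$ equal to $0$ for $s\le1/5$ and to $1$ for $s\ge2/5$. Choose a smooth $\chi_1(s)$ equal to $1$ for $s\le3/5$ and to $0$ for $s\ge4/5$. With the $1$-form $\alpha=\det(e,w,dw)$, define
$$\Psi=2\,\mathcal D(\chi|u|^2x)+d(\chi\,\alpha\wedge dr)+\delta\,\mathcal D(\chi_1x).$$
This form is smooth and closed on $\mathbb R^6\setminus\{0\}$.

By (7),
$$\mathcal D(|u|^2x)[z,A]=|u|^2+2u\cdot Be.$$
Next take an oriented orthonormal basis with $e_3=e$. For $i=1,2$ we have $\partial_ie=e_i/r$ and $e\cdot\partial_iw=-u_i$. Therefore
$$\begin{aligned}(d\alpha\wedge dr)[z,A]&=2\det(e,\partial_1w,\partial_2w)+\det(\partial_1e,w,\partial_2w)-\det(\partial_2e,w,\partial_1w)\\&=2\det B'-|u|^2,\end{aligned}$$
where $B'$ is the compression of $B$ to $e^\perp$. So for $s>4/5$,
$$\Psi[z,A]=N(B,u):=|u|^2+4u\cdot Be+2\det B'.\tag{9}$$

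For small $\delta>0$ we also have
$$\Psi[z,0]>0\quad\text{whenever }y\ne0.\tag{10}$$
Indeed, on a horizontal plane $B=-tI$, and $\chi$ is a nondecreasing function of $r$. So the first two terms of $\Psi$ contribute at least $\chi(|u|^2+2t^2)\ge\chi|y|^2/r^2$. The third term equals $3\delta$ for $s\le3/5$ and vanishes for $s\ge4/5$. In between it is $O(\delta)$, while $\chi|y|^2/r^2\ge9/16$. Fix such a $\delta$.

When $B=\lambda I$ we have $N=|u|^2+2\lambda^2$. Thus $N$ is positive definite on the subspace $B^\circ=0$. It follows that, for small $\epsilon>0$, both quadratic forms
$$c_0|B^\circ|^2+\epsilon N(B,u)\qquad\text{and}\qquad q(B)+\epsilon N(B,u)\tag{11}$$
are positive definite in $(B,u)$ with $u\perp e$, uniformly in $e$.

Put $\phi_1=\phi_0-\epsilon\Psi$. Consider first the open set $\{s>4/5,\ |A|<1\}$. Since $A^\circ=B^\circ$, (8), (9) and (11) give $\phi_1\le1$ there. Equality forces $B=0$, $u=0$ and $E(A)=0$, hence $A=0$ and $y=0$.

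On the compact complement of that set, $\Psi>0$ wherever $\phi_0=1$, by (10). So $\phi_1<1$ on the complement if $\epsilon$ is small.

Fix such an $\epsilon$. Then $\phi_1\le1$ on $S^5\times\mathrm{Gr}$, with equality only at pairs $(z,P_0)$ with $z\in P_0$.

### Step 3. Calibrating the nearby planes

Let
$$\kappa(t)=E(tI)=(1+t^2)^{3/2}-1-\tfrac32t^2=\tfrac38t^4+O(t^6).$$
Choose a smooth $\beta:\mathbb R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put
$$\ell(t)=\beta(t/\tau)\sqrt{\kappa(t)},\qquad k=\kappa-\ell^2,\qquad Z=\tfrac13\big(k(t)x+k'(t)w\big).$$
Then $\|k\|_{C^2}=O(\tau^2)$, and $|\ell'(t)|\le C|t|$ for $|t|\le1$, uniformly in $\tau$. By (7),
$$\mathcal DZ[z,A]=k+\tfrac13k'\operatorname{tr}B+\tfrac13k''\,u\cdot(u+B^Te).$$

The function $E$ is invariant under orthogonal conjugation, so its gradient at $tI$ is $\frac13\kappa'(t)I$. Taylor's theorem and (8) give
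$$E(tI+B)=\kappa+\tfrac13\kappa'\operatorname{tr}B+q(B)+O\big((|t|+|B|)|B|^2\big).$$
Hence, for $|y|/r$ and $|A|$ small,
$$\begin{aligned}J(A)-(\phi_1+\mathcal DZ)[z,A]={}&\ell^2+\tfrac23\ell\ell'\operatorname{tr}B+q(B)+\epsilon N(B,u)\\&+O\big((|t|+|B|+\tau)(|B|^2+|u|^2)\big).\end{aligned}\tag{12}$$
The sum of the first two terms is at least $-\frac19\ell'^2(\operatorname{tr}B)^2=-O(t^2|B|^2)$.

By (11), there is therefore $\rho>0$ such that, for all $\tau<\rho$, the expression (12) is nonnegative on
$$\mathcal O=\{|y|<\rho r,\ |A|<\rho\}.$$
It vanishes when $u=0$, $B=0$ and $|t|\le\tau$, that is, on the tangent planes of these $P_t$.

Let $\chi_2$ be a smooth cutoff, homogeneous of degree $0$, equal to $1$ on $\{|y|\le\rho r\}$ and supported in $\{|y|\le2\rho r\}$. Set
$$\phi=\phi_1+\mathcal D(\chi_2Z).$$
On $\mathcal O$ we have just shown that $\phi\le1$. On the compact complement of $\mathcal O$, Step 2 gives $\phi_1\le1-c$ for some $c>0$ independent of $\tau$. Moreover $\mathcal D(\chi_2Z)\to0$ uniformly as $\tau\to0$.

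So for small $\tau$, the form $\phi$ is smooth and closed on $\mathbb R^6\setminus\{0\}$, has comass at most $1$, and calibrates every $P_t$ with $|t|\le\tau$. A current calibrated by a form with one singular point is mass-minimizing [HL, Theorem II.4.9]. ∎
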